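# Tamagawa ratios and Selmer moments over function fields via the stable cohomology of spaces of rational curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of magnitude of moments of $\ell$-Selmer groups in families of abelian varieties over $\mathbb F_q(t)$ parameterized by projective space, for fixed $q$ of large characteristic. We assume that $\ell$ is odd and that the $\ell$-torsion has no geometrically trivial composition factor. The moments grow like those of Tamagawa ratios, as conjectured by Koymans and Smith. The main input is a computation, in a linear range of degrees, of the cohomology of certain covers of spaces of rational curves.

## 1. Introduction

The heuristics of Poonen and Rains [PR] predict that $\ell$-Selmer groups of elliptic curves have bounded moments. In many natural families the moments are unbounded. When an isogeny changes many Tamagawa numbers, the Greenberg–Wiles formula forces the Selmer group to be large. In response to a question of Bhargava, Koymans and Smith [KS, §§1.2, 2.1] conjectured that this is the only cause of large moments. They predict that, in a geometric family of abelian varieties, the Selmer moments have the same order as the moments of the largest Tamagawa ratio.

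Koymans and Smith proved their conjecture when the $\ell$-torsion module is constant in the family. When the module varies, the geometry of numbers handles special families and small $\ell$; see [BSW] for the case of global fields.

Over $\mathbb F_q(t)$, Selmer statistics for the family of all elliptic curves are known if one first lets $q\to\infty$ [Lan, FLR]. For fixed $q$, quadratic twist families are treated in [EL, LL2] using the homology of Hurwitz spaces, for which see also [EVW, LL1, Ma]. That approach relies on twists being parameterized by configuration spaces. Moreover, for odd $\ell$, the Tamagawa ratios in a twist family are bounded.

In this paper, we prove the function field form of the Koymans–Smith conjecture for families over projective space in which no composition factor of the $\ell$-torsion is constant.

### 1.1. Results toward the Koymans–Smith conjecture

**Notation 1.1.1.** Let $\Delta\in\mathbb Z[x_0,\dots,x_m]$ be a squarefree form of degree $\delta$, with $m\ge1$. Let $U\subset\mathbb P^m$ be the locus $\Delta\neq0$, with finitely many primes inverted. Let $\mathcal A\to U$ be a nonzero abelian scheme and let $\ell$ be an odd prime. We assume:

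**(H)** As a module for $\pi_1(U_{\overline{\mathbb Q}})$, the group $\mathcal A[\ell]$ has no trivial composition factor.

Let $\Omega_d$ be the set of $s\in\mathbb F_q[t]^{m+1}$ with entries of degree at most $d$ and $\Delta(s)\ne0$. Each $s\in \Omega_d$ gives an abelian variety $A_s$ over $\mathbb F_q(t)$. For a finite étale subgroup $T\subset\mathcal A[\ell]$ over $U_{\mathbb F_q}$, put
$$\mathcal T_v(s,T)=\frac{c_v(A_s/T_s)}{c_v(A_s)},\qquad \mathcal T(s)=\max_T\prod_v\mathcal T_v(s,T),$$
where $c_v$ is the Tamagawa number at the place $v$. We write $\mathbb E_d$ for the average over $\Omega_d$.

**Theorem 1.1.2.** *Assume* (H) *and fix an integer $\kappa_0\geq 1$. There is a $p_0$, depending only on $\mathcal A$, $\ell$ and $\kappa_0$, with the following property. If $\mathbb F_q$ has characteristic at least $p_0$ and $\kappa\in[0,\kappa_0]$ is real, then as $d\to\infty$,*
$$\mathbb E_d\left[\left(\frac{|\operatorname{Sel}_\ell A_s|}{\mathcal T(s)}\right)^{\kappa}\right]\ll1
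\qquad\text{and}\qquad
\mathbb E_d\big[|\operatorname{Sel}_\ell A_s|^\kappa\big]\asymp\mathbb E_d\big[\mathcal T(s)^\kappa\big]\asymp d^{\beta(\kappa)}.$$
*The exponent $\beta(\kappa)$ is the maximum of the locally defined numbers $\beta(T,\kappa)$ of Lemma 5.1.2.*

We prove Theorem 1.1.2 in §5.4.

**Example 1.1.3.** Put $P=a^2+22ab+125b^2$ and consider
$$y^2=x^3-3(a^2+10ab+5b^2)P\,x+2(a^2+4ab-b^2)P^2 .$$
This family has a $5$-isogeny, and its discriminant is a constant times $ab^5P^3$. The fibers over $P=0$ have inertia of order $4$, so (H) holds for $\ell=5$.

If $q$ is a square, both multiplicative fibers are split. The local ratio of the isogeny is $5$ along one of them, $1/5$ along the other, and $1$ elsewhere. Hence $\beta(\kappa)=5^\kappa+5^{-\kappa}-2$. In particular, the average size of the $5$-Selmer group has order $d^{16/5}$.

**Remark 1.1.4.** For elliptic curves, (H) says that the generic fiber has no point of order $\ell$ over $\overline{\mathbb Q}(U)$. It holds for every non-isotrivial family when $\ell\ge11$, since $X_1(\ell)$ then has positive genus.

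**Remark 1.1.5.** We do not prove the full conjecture. Koymans and Smith work over $\mathbb Q$, and they allow inhomogeneous families, weighted heights, $\ell=2$ and trivial composition factors. Also, our $p_0$ grows with $\kappa_0$.

Their Tamagawa bound is a maximum over all Galois submodules of $A_s[\ell]$. Up to a constant, it lies between $\mathcal T(s)$ and $|\operatorname{Sel}_\ell A_s|$, so Theorem 1.1.2 holds for it as well.

### 1.2. Stable cohomology of spaces of rational curves

Let $X_d$ be the space of degree $d$ maps $s:\mathbb P^1\to\mathbb P^m$ transverse to $\{\Delta=0\}$. Put $M=\mathcal A[\ell]^{\kappa_0}$ and $W=M\oplus M^*$, where $*$ denotes the Cartier dual. Let $F$ be the local system on $X_d$ whose fiber at $s$ is the space of functions on $H^1(s^{-1}U,M)$. Its Frobenius traces bound the $\kappa_0$th power of the size of the Selmer group.

In §2.3 we attach a subsheaf $F^{L,\xi}\subset F$ to each Lagrangian submodule $L\subset W$ and each $\xi\in H^1(U,L^*)$. The traces of these subsheaves are bounded by products of local factors.

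**Theorem 1.2.1.** *Assume* (H). *There is a $c>0$ such that, over $\overline{\mathbb F}_p$ for all large $p$, the map*
$$\bigoplus_{L,\xi}H^i(X_d,F^{L,\xi})\to H^i(X_d,F)$$
*is an isomorphism for $i\le cd-3$.*

This is a special case of Theorem 4.1.1, which also allows congruence conditions on $s$.

### 1.3.idea of the proof

The space $X_d$ is not a configuration space, and we do not compare its cohomology with that in characteristic zero.

Instead, we let $s$ degenerate to a curve with many lines attached. At each node, $F$ decomposes according to a *charge* in $W$. We keep the summands in which each block of nodes has charges generating a Lagrangian. These summands form a cube of sheaves.

A Lefschetz argument shows that the faces of high dimension in this cube have no cohomology in low degrees. This reduces the theorem to curves with many attached lines. On such a curve we drag the lines around, and this kills the low-degree cohomology of everything outside the contribution of the pairs $(L,\xi)$. A sieve then gives Theorem 1.1.2.

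**Remark 1.3.1.** Several ingredients are due to others. The cube is a relative of the Koszul complex in [EVW]. For Hurwitz spaces, splitting stable homology according to subgroups, and removing unwanted terms by dragging a labeled point, appears in [LL1, §4]. The gluing formalism is that of finite gauge theory [FQ], and combs come from [KMM]. Li [Li] used Lefschetz theorems to compute cohomology of moduli spaces near loci of degeneration. The sieve combines the methods of Shiu [Shi] and Brun–Hooley [FH]; a sieve of Shiu's type is applied to Selmer groups in [KS].

### 1.4. Outline

We set up notation in §2. In §3, we describe how $F$ behaves when a curve is cut or a node is moved. We prove the cohomological theorem in §4 and deduce Theorem 1.1.2 in §5. Appendix A bounds Betti numbers.

## 2. Notation for spaces of rational curves

### 2.1. The coefficients

Until §5, we work over $\overline{\mathbb F}_p$, or over $\mathbb C$ when stated, and we identify $\mu_\ell$ with $\mathbb F_\ell$. Fix a nontrivial character $\psi:\mathbb F_\ell\to\overline{\mathbb Q}_\ell^\times$.

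Let $\Gamma$ be the geometric monodromy group of $M$, and let $\widetilde U\to U$ be the corresponding cover. Give $W$ the symmetric pairing
$$\langle(a,\chi),(a',\chi')\rangle=\chi(a')+\chi'(a).$$
A *Lagrangian* is a $\Gamma$-submodule $L\subset W$ with $L=L^\perp$. Hypothesis (H) implies that $\delta\ge2$ and that
$$N^\Gamma=N_\Gamma=0\quad\text{for every subquotient } N \text{ of } W.\tag{2.1}$$

We take $p$ so large that $\Delta$ remains squarefree, that $\Gamma$ and $H^1(\widetilde U,\mathbb F_\ell)$ are as in characteristic zero, and that $p>|M|\cdot|\mathrm{GL}(\mathcal A[\ell])|$. The positive constants $c$ and $C$ depend only on $\mathcal A,\ell,\kappa_0$, and may change from line to line.

### 2.2. Transverse maps

**Definition 2.2.1.** A *congruence condition* is an effective divisor $\mathfrak n\subset\mathbb P^1$ with a map $\sigma:\mathfrak n\to\mathbb P^m$ such that
$$0<\operatorname{ord}_x\Delta(\sigma)<\operatorname{mult}_x\mathfrak n\qquad\text{for all }x\in\mathfrak n.$$
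Let $X_d$ be the space of degree $d$ maps $s$ extending $\sigma$ for which $\Delta(s)$ has only simple zeros outside $\mathfrak n$. Put $C_s=s^{-1}(U)$. A line is *transverse* if the restriction of $\Delta$ to it is squarefree.

Let $\mathcal E\subset\mathcal O^{m+1}$ be the sheaf of sections whose restriction to $\mathfrak n$ is a multiple of $\sigma$. Then $X_d$ is the complement of a hypersurface in $P_d=\mathbb PH^0(\mathcal E(d))$. We have $H^1(\mathcal E(d))=0$ for $d\ge\deg\mathfrak n-1$.

**Lemma 2.2.2.** *If $d>\deg\mathfrak n$, then $X_d$ is nonempty. For every $s\in X_d$, the group $\pi_1(C_s)$ surjects onto every finite quotient of $\pi_1(U)$ of order prime to $p$.*

*Proof.* Sections of $\mathcal E(d)$ can be prescribed on any subscheme of length two. Since $\Delta$ is squarefree, a double zero at a given point outside $\mathfrak n$ is a condition of codimension at least two. So $X_d\neq\emptyset$.

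Let $\mathcal C\to X_d$ be the family of curves $C_s$. Away from the diagonal, evaluation $\mathcal C\times_{X_d}\mathcal C\to U\times U$ is smooth with geometrically irreducible generic fiber. Let $\mathcal C'$ be the pullback to $\mathcal C$ of a connected Galois cover of $U$ of degree prime to $p$. Then $\mathcal C'\times_{X_d}\mathcal C'$ is irreducible, so the geometric generic fiber of $\mathcal C'\to X_d$ is connected. The punctures are étale over $X_d$ and the cover is tame, so all fibers are connected. ∎

### 2.3. The local systems

Fix a set $S$ of points of $\mathfrak n$, with a tangential base point at each. Let $H(s)$ be the group of $s^*M$-torsors on $C_s$ equipped with trivializations at these base points. We call the trivializations *frames*. Let $F$ be the lisse sheaf on $X_d$ of $\overline{\mathbb Q}_\ell$-valued functions on $H(s)$.

We write $H_1(C_s,N)$ for $H^1_c(C_s,N)$. Let $\alpha=(\alpha',\alpha'')\in H_1(C_s,M\oplus M^*)$. Then $\alpha'$ defines an element of $H(s)$, and $\alpha''$ defines a linear form on $H(s)$. Set
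$$(\rho(\alpha)f)(h)=\psi\big(\alpha''(h+\alpha'/2)\big)\,f(h+\alpha').$$
A direct computation gives
$$\rho(\alpha)\rho(\beta)=\psi(\alpha\cdot\beta/2)\,\rho(\alpha+\beta),\tag{2.2}$$
where the dot is the intersection pairing with coefficients in $W$. In particular, $\rho$ is a representation of $H_1(C_s,L)$ whenever $L$ is isotropic.

**Definition 2.3.1.** Let $L$ be a Lagrangian and let $\xi\in H^1(U,L^*)$. Then $s^*\xi$ defines a character of $H_1(C_s,L)$. We call such characters *special*, and we let $F^{L,\xi}\subset F$ be the corresponding eigensheaf. There are at most $C$ pairs $(L,\xi)$.

**Lemma 2.3.2.** *Let $D\subset C_s$ be a dense open subset and let $\widetilde D=D\times_U\widetilde U$. The map $H^1(U,L^*)\to H^1(D,L^*)$ is injective. Suppose that $w_1,\dots,w_r$ generate $L$ as a module and that $\eta\in H^1(D,L^*)$ is not special. Then some $\eta(w_a)\in H^1(\widetilde D,\mathbb F_\ell)$ is not pulled back from $\widetilde U$.*

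*Proof.* Let $\Gamma'$ be the Galois group over $U$ of the maximal abelian cover of $\widetilde U$ of exponent $\ell$. Then $H^1(U,L^*)=H^1(\Gamma',L^*)$. By Lemma 2.2.2, $\pi_1(D)$ surjects onto $\Gamma'$, which gives injectivity.

The $w\in L$ for which $\eta(w)$ vanishes on the kernel of this surjection form a submodule. If that submodule is $L$, then $\eta$ is inflated from $\Gamma'$. ∎

## 3. Charges

This section contains the facts about monodromy that we need. We describe cutting and dragging in §3.1, and pass to characteristic $p$ in §3.2. In §3.3, we show that invariant vectors are detected by Lagrangian charges. In §3.4, we treat a single attached line.

### 3.1. Cutting and dragging

The definitions of $F$ and $\rho$ make sense for any oriented surface $\Sigma$ with a $\Gamma$-torsor and with base points at some punctures or boundary circles.

Let $\nu$ be an oriented circle on which the $\Gamma$-torsor is trivialized. The operators $\rho(\nu\otimes u)$, for $u\in W$, commute. We say that a vector has *charge* $w$ along $\nu$ if they act on it by $\psi(\langle u,w\rangle)$. We denote the space of such vectors by a subscript $w$.

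Suppose $\nu$ is a boundary circle with a base point. Up to orientation conventions, a function has charge $(a,\chi)$ when it is supported on torsors with monodromy $a$ and transforms by $\psi\circ\chi$ under change of frame. In particular, $F(\Sigma)_0$ is the space attached to the surface obtained by capping $\nu$ with a disc.

**Lemma 3.1.1.** *If $\nu$ cuts $\Sigma$ into $\Sigma_1$ and $\Sigma_2$, then*
$$F(\Sigma)_w=F(\Sigma_1)_w\otimes F(\Sigma_2)_w .$$
*This is compatible with mapping classes and operators $\rho$ supported on either piece. The Dehn twist along $\nu$ acts on this space by $\psi(\pm\langle w,w\rangle/2)$.*

*Proof.* A torsor on $\Sigma$ is a pair of torsors framed at a point of $\nu$, with equal monodromy along $\nu$, taken modulo simultaneous change of frame. Decomposing functions by monodromy and by the character of the change of frame gives the formula. The Dehn twist changes one of the two frames by the monodromy. ∎

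**Lemma 3.1.2.** *Suppose $\Sigma$ is connected with monodromy group $\Gamma$. Let $\nu$ be a boundary circle as above, and suppose $w$ generates an isotropic submodule $T$. Dragging $\nu$ around a loop $\gamma$ with trivial $\Gamma$-monodromy acts on $F(\Sigma)_w$ by $\rho(\pm\gamma\otimes w)$.*

*Proof.* Glue to $\nu$ a punctured disc $\Sigma'$ with monodromy group $\Gamma$. Extend the dragging map $\tau$ by the identity on $\Sigma'$.

By (2.1), $H_0(\Sigma,T)=H_0(\Sigma',T)=0$. So there is an $\alpha\in H_1(\Sigma\cup\Sigma',T)$ crossing $\nu$ with coefficient $w$. By (2.2), after fixing signs, $\rho(\alpha)$ maps the vectors of charge $0$ isomorphically onto those of charge $w$.

The map $\tau$ fixes vectors of charge $0$, because it is isotopic to the identity on the capped surface. Also, $\tau\alpha=\alpha\pm\gamma\otimes w+\nu\otimes u$ for some $u\in T$. Since $T$ is isotropic, for $f$ of charge $0$ we obtain
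$$\tau\rho(\alpha)f=\rho(\tau\alpha)f=\rho(\pm\gamma\otimes w)\rho(\alpha)f .$$
Now apply Lemma 3.1.1. ∎

### 3.2. Passing to characteristic $p$

**Lemma 3.2.1.** *Lemmas 3.1.1 and 3.1.2 hold over $\overline{\mathbb F}_p$, as isomorphisms of lisse sheaves compatible with $\rho$, in the following settings.*

1. *Over the space of smoothing directions of a family of stable pointed curves of genus zero. Here the circles are the vanishing cycles.*
2. *Over the locus of distinct punctures in a strict henselization at which punctures collide. Here the circles surround the points of collision, and the factor for each disc depends only on the punctures and the $\Gamma$-torsor in that disc.*
3. *For points moving on a fixed punctured line.*

*Proof.* This is tame specialization. A $\Gamma$-torsor together with an $M$-torsor is a cover with group $M\rtimes\Gamma$, which has order prime to $p$. Hence the groups $H$ and $H_1(-,W)$, and the maps between them, are pulled back from finite étale objects over Hurwitz stacks. These are defined over the Witt vectors of $\overline{\mathbb F}_p$.

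Order the punctures and take the Fulton–MacPherson compactification. The covers are tame along its relative normal crossings boundary [ACV, GM]. In each setting, the desired isomorphism amounts to an isomorphism of Kummer étale covers of a locus that is smooth and proper over the Witt vectors. This locus is the closure of a stratum in (1), the fiber over the collision in (2), and the compactified space of the moving points in (3). In (2), we use proper base change to pass from the fiber to its henselian neighborhood.

Isomorphisms of such covers over $\mathbb C$ specialize uniquely. By uniqueness, they remain equivariant for reordering the punctures. ∎

### 3.3. Detecting invariant vectors

A *comb* is a transverse map, called the *handle*, with transverse lines, called *teeth*, attached at distinct points lying over $U$. Any subset of its nodes can be smoothed. The charge at a node gives a well-defined $\Gamma$-orbit in $W$.

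Put $r=\dim W+1$. For $z\in U$, let $R(z)$ be the space of maps $b$ of degree $3r$ with $b(\infty)=z$ and $\Delta(b)$ squarefree. We define $F$ on $R(z)$ by treating $\infty$ as a boundary circle with a base point.

**Proposition 3.3.1.** *For large $p$, there is a dense open $U_1\subset U$ with the following property. For $z\in U_1$, every nonzero global section of $F$ on $R(z)$ has a nonzero component, on combs with $r$ teeth, whose charges generate a Lagrangian.*

*Proof.* The assertion is the injectivity of a map between two $H^0$ groups in a fixed family of finite type. By generic base change [Del1], it suffices to prove it over $\mathbb C$. There, a general line through any point of $U$ is transverse, and the spaces of combs are connected.

Let $\varphi\ne0$ be a global section. Say that a sequence of orbits $(o_1,\dots,o_n)$ *occurs* if $\varphi$ has a nonzero component with these charges on combs with $n$ teeth. Subsequences of an occurring sequence occur. If $n<r$, then some extension by one more orbit occurs.

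Among occurring sequences of length at most $r$, choose one generating a maximal submodule $T$. After discarding redundant terms, its length $n$ is less than $r$. Let $\varphi'$ be the corresponding component. Let $T'$ be generated by all orbits $o$ such that $(o_1,\dots,o_n,o)$ occurs. By maximality, $T'\subset T$.

We first show that $T\subset T'^\perp$. Take a nonzero component with charges $w_1,\dots,w_n,w$. By Lemma 2.2.2, we can move the last tooth next to the $a$th tooth so that its charge becomes $gw$, for any given $g\in\Gamma$. Circling one of these teeth around the other acts by $\psi(\pm\langle w_a,gw\rangle)$, by the Dehn twist formula. Since $\varphi$ is invariant, $\langle w_a,gw\rangle=0$.

We next show that $T'^\perp\subset T'$. Keep the first $n$ teeth, and let the handle break off a double cover of a transverse line $\lambda$. Choose an arc in $\lambda\cap U$ joining the two branch points and avoiding the image of the node. Let $\nu$ be its preimage.

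Shrinking the arc breaks the double cover into two copies of $\lambda$, with vanishing cycle $\nu$. Smoothing the inner node then gives a comb with $n+1$ teeth. So the charges of $\varphi'$ along $\nu$ lie in $T'$. Equivalently, $\rho(\nu\otimes u)\varphi'=\varphi'$ for all $u\in T'^\perp$.

Apply this to two arcs that together form a simple loop with monodromy $g$. The two circles meet at the two ramification points, with opposite signs. Therefore (2.2) gives
$$\langle u,(1-g)u'\rangle=0\qquad\text{for all }u,u'\in T'^\perp .$$
Such elements $g$ generate $\Gamma$. So $\Gamma$ acts trivially on $T'^\perp/(T'\cap T'^\perp)$, and this module is zero by (2.1).

Thus $T\subset T'^\perp\subset T'\subset T$, and $T$ is Lagrangian. Finally, extend the sequence to an occurring sequence of length $r$. By maximality, it still generates $T$. ∎

### 3.4. The contribution of one tooth

Let $\mathfrak L$ be the variety of pairs consisting of a point of $\widetilde U$ and a transverse line through its image. The map $f:\mathfrak L\to\widetilde U$ is smooth of relative dimension $m-1$.

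Suppose $w$ generates an isotropic submodule. The charge $w$ factor of a tooth then defines a lisse sheaf $G_w$ on $\mathfrak L$. Put $\mathcal R_w=R^{2m-2}f_!G_w^\vee$. We shrink $U_1$ so that all the $\mathcal R_w$ are lisse over it.

**Lemma 3.4.1.** *Over $U_1$, the sheaf $\mathcal R_w$ is a sum of rank one sheaves attached to classes in $H^1(\widetilde U,\mathbb F_\ell)$.*

*Proof.* Over $U_1$, the sheaf $f^*\mathcal R_w$ is a quotient of $G_w^\vee$. Restrict to a general line $\lambda$ and move the marked point along it. By Lemma 3.1.2, we obtain a sum of characters of order dividing $\ell$, unramified over $\lambda\cap U$.

By Bertini's theorem, restriction to $\lambda$ does not shrink the monodromy group of $\mathcal R_w$. So $\mathcal R_w$ is itself a sum of characters of order dividing $\ell$. The line meets each divisorial component of $U\setminus U_1$ transversely, so these characters are unramified on $\widetilde U$. ∎

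## 4. Computing the stable cohomology

We state the main theorem and construct the cube in §4.1. In §4.2, we treat combs with many teeth. In §§4.3 and 4.4, we treat faces of high dimension. We combine the two in §4.5.

### 4.1. The main result and the cube

**Theorem 4.1.1.** *There is a $c>0$ with the following property. If $p$ is large and $\deg\mathfrak n\le cd$, then for any set $S$ of framed points, the map*
$$\bigoplus_{L,\xi}H^i(X_d,F^{L,\xi})\to H^i(X_d,F)$$
*is an isomorphism for $i\le cd-3$.*

Fix a small constant $c_1$, put $k=\lfloor c_1d\rfloor$, and assume $\deg\mathfrak n\le c_1d$. Let $Q=(\mathbb P^1)^{rk}$ parameterize $k$ *blocks* of marked points $y_j=(y_{j1},\dots,y_{jr})$. Let $f_j$ be the binary form whose divisor is the $j$th block.

**Construction 4.1.2.** Consider the scheme of triples $(s,y,v)$, where $(s,y)\in P_d\times Q$ and each $v_j=[v_{j1}:\dots:v_{jr}]$ is a line in $\bigoplus_a\mathcal E(d)|_{y_{ja}}$ containing $(s(y_{ja}))_a$. For $J\subset\{1,\dots,k\}$, let $E_J^\circ$ be the locus where:

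- $s=s_J\prod_{j\in J}f_j$ with $s_J\in X_{d-r|J|}$;
- for $j\in J$, each $y_{ja}$ differs from all other marked points and satisfies $s_J(y_{ja})\in U_1$;
- for $j\in J$, the vectors $s_J(y_{ja})$ and $v_{ja}$ span a transverse line.

Let $Y$ be the union of the $E_J^\circ$, and let $\pi:Y\to P_d\times Q$ be the projection.

Near $E_J^\circ$, the values $s(y_{ja})$ for $j\in J$ are independent coordinates, and we have blown up their vanishing one block at a time. So $Y$ is smooth, and the complement of
$$\iota:E_\emptyset^\circ=X_d\times Q\hookrightarrow Y$$
is a normal crossings divisor with strata $E_J^\circ$. A point of $E_J^\circ$ determines a comb with handle $s_J$ and $r|J|$ teeth.

**Definition 4.1.3.** Let $B_J$ be the summand of $(\iota_*F)|_{E_J^\circ}$ on which the charges in each block $j\in J$ generate a Lagrangian. Let $B_J^{L,\xi}\subset B_J$ be the summand on which

- all these Lagrangians equal $L$, and
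- the group $H_1(-,L)$ of the handle, punctured at the nodes, acts through $\xi$.

The second condition places no restriction on the teeth. We have $B_\emptyset=F$ and $B_\emptyset^{L,\xi}=F^{L,\xi}$.

Let $\mathcal B_J$ be the underived direct image of $B_J$ on $Y$. It is a summand of the restriction of $\iota_*F$ to the closure of $E_J^\circ$. Restriction followed by projection gives maps $\mathcal B_J\to\mathcal B_{J'}$ for $J\subset J'$. These form a commutative cube.

The analogous sheaves $\mathcal B_J^{L,\xi}$ form a subcube. Indeed, a special character is trivial on a vanishing cycle, so the charges at new nodes lie in $L^\perp=L$.

Put $K_J=\mathcal B_J\otimes R\iota_*\overline{\mathbb Q}_\ell$. The monodromy along the boundary is finite and tame, so $K_\emptyset=R\iota_*F$. More generally, $K_J$ is an iterated extension of derived direct images of $B_J[-a]$ with $a\ge0$. Define the *face*
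$$\Phi_J=\operatorname{Tot}\Big(K_J\to\bigoplus_{j\notin J}K_{J\cup\{j\}}\to\cdots\Big),$$
with $K_J$ in degree $0$. Define $K_J^{L,\xi}$ and $\Phi_J^{L,\xi}$ in the same way.

### 4.2. Combs with many teeth

**Lemma 4.2.1.** *Let $\widetilde D\to D$ be a connected finite étale cover of a smooth curve. Let $\mathcal L_1,\dots,\mathcal L_n$ be nontrivial rank one local systems on $\widetilde D$. Let $Z\subset\widetilde D^n$ be the locus of tuples with distinct images in $D$. Then $H^i_c(Z,\boxtimes\mathcal L_a)=0$ for $i>3n/2$.*

*Proof.* Use the Orlik–Solomon resolution of the extension by zero. Its term in degree $b$ is a sum of sheaves supported on the preimages of partial diagonals of codimension $b$.

Each such preimage has at least $n-2b$ factors of the form $(\widetilde D,\mathcal L_a)$, and $H^2_c(\widetilde D,\mathcal L_a)=0$. So it contributes only in degrees at most
$$b+2(n-b)-\max(n-2b,0)\le3n/2. \qquad ∎$$

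For $J\neq\emptyset$, the sum of the $B_J^{L,\xi}$ in $B_J$ is direct, by Lemma 2.3.2.

**Proposition 4.2.2.** *For $J\ne\emptyset$ and $i<|J|/(4|W|^r)$, we have*
$$H^i\Big(E_J^\circ,\ B_J\big/\textstyle\bigoplus_{L,\xi}B_J^{L,\xi}\Big)=0 .$$

*Proof.* By Poincaré duality, we must show that the compactly supported cohomology of the dual sheaf lies at least $|J|/(4|W|^r)$ degrees below the top degree. We may pass to the cover on which each node is lifted to $\widetilde U$, and then fix all the charges.

By Lemmas 3.1.1 and 3.2.1, the sheaf is the tensor product of a factor for the handle and the sheaves $G_w$ for the teeth. All the Dehn twists act trivially. So the sheaf is pulled back along the smooth map that remembers only the line determined by each $v_{ja}$, and we may work on the target of this map.

Push forward along the choices of lines. This gives external products of sheaves $R^{2m-2-b}f_!G_w^\vee$, one for each tooth. Terms with $\sum b\ge|J|/2$ already satisfy the bound.

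In any other term, at least $|J|/2$ blocks carry only the sheaves $\mathcal R_w$. Among these, there is a set $J_0$ of at least $|J|/(2|W|^r)$ blocks with the same charges $(w_1,\dots,w_r)$. Let $L$ be the Lagrangian generated by these charges.

Fix the handle and all marked points outside the blocks in $J_0$. Decompose the handle factor by characters $\eta$ of $H_1(-,L)$. Each $\eta$ is unramified at the nodes in $J_0$, so the decomposition persists as those nodes move.

No special $\eta$ appears. If all blocks in $J$ generate $L$, we have divided out the special characters. Otherwise some node has charge outside $L=L^\perp$, and every $\eta$ is ramified at that node.

By Lemma 3.1.2, the $\eta$-summand is a multiple of the external product of the characters $\pm\eta(w_a)$ over the moving nodes. By Lemma 2.3.2, there is an index $a$ for which $\eta(w_a)$ does not come from $\widetilde U$. By Lemma 3.4.1, it stays nontrivial after tensoring with any summand of $\mathcal R_{w_a}$.

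Now fix all nodes except the $a$th node of each block in $J_0$. Lemma 4.2.1 saves $|J_0|/2$ degrees, as required. ∎

### 4.3. A local computation

Choose $s_0\in X_{d-k-3rk}$ whose image meets $U_1$. Let
$$Z=\Big\{\Big(s_0\,g\prod_jf_j^3,\ y\Big):\ \deg g=k,\ y\in Q\Big\}\subset P_d\times Q .$$
Thus $Z\cong\mathbb P^k\times Q$. We call a block $j$ *standard* at a point of $Z$ if:

- all its marked points equal one point $x_j$;
- no other marked point equals $x_j$;
- $g(x_j)\ne0$ and $s_0(x_j)\in U_1$.

**Lemma 4.3.1.** *Let $I$ be a set of blocks, disjoint from $J$, that are standard at $x\in Z$. Then the stalks at $x$ of $R\pi_*\Phi_J$ and $R\pi_*\Phi_J^{L,\xi}$ lie in degrees at least $|I|$.*

*Proof.* We work on the affine cone over $P_d$, strictly locally at $x$. We first factor the space, then factor the sheaves, and finally examine one factor.

*The space.* By Hensel's lemma, the divisor of $\Delta(s)$ splits as
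$$h_\infty+h_0+\sum_{j\in I}h_j .$$
Here $h_j$ specializes to a multiple of $x_j$. The divisor $h_0$ collects the zeros specializing to $\mathfrak n$ or to the remaining zeros of $g\prod f_j$. The divisor $h_\infty$ is étale. Put
$$D_j=2h_j+2\operatorname{div}f_j\quad(j\in I),\qquad D_0=\mathfrak n+2h_0+2\sum_{j\notin I}\operatorname{div}f_j .$$

For $j\in I\cup\{0\}$, let $\mathcal D_j$ be the germ of the space of the following data: the divisor $h_j$, the marked points occurring in $D_j$, and a section of $\mathcal E(d)|_{D_j}$ on which $\Delta$ vanishes along $h_j$.

We have $\sum\deg D_j\le Cc_1d$. So for small $c_1$, sections of $\mathcal E(d)$ can be prescribed independently on all the $D_j$. Hence the map to $\prod\mathcal D_j$ is smooth. Each condition in Construction 4.1.2 involves a single factor. Therefore $Y$ is locally the pullback of a product $\prod Y_j$, with $Y_j\to\mathcal D_j$.

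*The sheaves.* The circle around $x_j$ has trivial $\Gamma$-monodromy, since $s_0(x_j)\in U$. Cut along these circles using Lemma 3.2.1(2). We obtain
$$F=\bigoplus_{w\in W^I}F_{0,w}\boxtimes\mathop{\boxtimes}_{j\in I}F_{j,w_j}.$$
The $\Gamma$-torsors on the pieces, and hence the factors, descend to the punctured germs $\mathcal D_j$. This is because the smooth map above is surjective on local fundamental groups.

The projection attached to a block $j\in I$ acts only on $F_{j,w_j}$. The projections for the other blocks act only on $F_{0,w}$. So $\Phi_J$ is locally a sum of pullbacks of external products.

The same holds for $\Phi_J^{L,\xi}$. Each piece of the handle has monodromy group $\Gamma$, by Lemma 2.2.2 applied to $s_0$ and to the rescaled maps in the next step. So Mayer–Vietoris and (2.1) give an exact sequence
$$\bigoplus_{\text{pieces}}H_1(\text{piece},L)\to H_1(\text{handle},L)\to L^I\to0 .$$
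The $\xi$-eigenspace of the left-hand group has charges in $L^I$. By (2.2), the quotient $L^I$ permutes these charges simply transitively. Hence projection to charge $w=0$ identifies $B_{J'}^{L,\xi}$ with the external product of the corresponding eigensheaves on the pieces. These identifications commute with the maps of the cube.

*One factor.* By smooth base change and the Künneth formula [Del1], each stalk is a sum of tensor products of stalks on the $\mathcal D_j$. Every factor lies in degrees $\ge0$. It remains to show that the factor for $j\in I$ has no $H^0$.

This $H^0$ consists of the invariant vectors of $F_{j,w_j}$ whose projection to Lagrangian charges vanishes on the boundary of $Y_j$. For the $(L,\xi)$-cube it is a subspace of this.

Choose a coordinate $t$ at $x_j$. The central section has the form $t^{3r}A(t)z$, where $z$ represents $s_0(x_j)$ and $A(t)$ is a matrix with $A(0)=1$. For $b\in R(z)$, consider the sections
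$$A(t)\,\epsilon^{3r}\,b(t/\epsilon),$$
and rescale the marked points in the same way. As $\epsilon\to0$, these sections tend to the center of $\mathcal D_j$, while the rescaled maps tend to $b$. The construction extends to combs.

So a nonzero invariant vector gives a nonzero global section of $F$ on $R(z)$, compatibly with the charges at the teeth. By Proposition 3.3.1, its projection to Lagrangian charges is nonzero. ∎

### 4.4. Faces of high dimension

We use three standard facts about the perverse $t$-structure [BBD, §§2.2, 4.1, 4.2]. Call a complex on a smooth variety $V$ *good* if it lies in ${}^pD^{\ge\dim V}$.

- The restriction of a good complex to a smooth subvariety is good.
- The local cohomology of a good complex along a closed subset of codimension $b$ lies in degrees $\ge b$.
- If $f$ is affine, then $Rf_!$ is left $t$-exact.

**Proposition 4.4.1.** *If $|J|\le k/2$, then $H^i(Y,\Phi_J)$ and $H^i(Y,\Phi_J^{L,\xi})$ vanish for $i<k/16$.*

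*Proof.* Let $\Psi$ be $R\pi_*$ of either complex.

We first restrict to $Z$. For $J'\supset J$, let $Z_{J'}\subset P_d\times Q$ be the locus where $\prod_{j\in J'}f_j$ divides $s$ in $\mathcal E(d)$. It is a projective bundle over $Q$, and it contains $Z$ as a subbundle of some codimension $b$.

The map $E_{J'}^\circ\to Z_{J'}$ is smooth. So the derived direct image of a lisse sheaf has costalks at closed points in degrees $\ge2\dim Z_{J'}$, and is therefore good. Locally on $Q$, the complement $Z_{J'}\setminus Z$ is a union of $b$ affine open sets. The compactly supported cohomology of a good complex on it therefore lies in degrees at least
$$\dim Z_{J'}-(b-1)-\dim Q=k+1 .$$
The complex $\Psi$ is built from such complexes, shifted to higher degrees. So it suffices to prove the vanishing for $R\Gamma(Z,\Psi)$. We also see that $\Psi|_Z$ is good.

Stratify $Z$ by recording, for each block $j$, the first $a$ with $y_{ja}\ne y_{j1}$. If there is no such $a$, call the block *collapsed*. It suffices to treat $R\Gamma_c(V,\Psi)$ for each stratum $V$.

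Suppose $V$ has $n$ blocks that are not collapsed. The complement of the diagonal in $\mathbb P^1\times\mathbb P^1$ is affine. So $V$ is the product of a proper variety and an affine variety of dimension $2n$. Hence $R\Gamma_c(V,\Psi)$ lies in degrees $\ge2n$, and we are done if $n\ge k/4$.

Otherwise, at least $k/4$ blocks outside $J$ are collapsed. Let $V'\subset V$ be the closed locus where at least $k/8$ of these fail to be standard. A collapsed block that is not standard sits at one of finitely many fixed points, at a zero of $g$, or at another marked point. So $V'$ has codimension at least $k/16$.

The local cohomology of $\Psi|_V$ along $V'$ thus lies in degrees $\ge k/16$. Away from $V'$, the complex lies in degrees $\ge k/8$ by Lemma 4.3.1. So $\Psi|_V$ lies in degrees $\ge k/16$, and so does its compactly supported cohomology. ∎

### 4.5. Proof of Theorem 4.1.1

Take fibers in each direction of the cube in turn. This expresses $K_\emptyset$ as an iterated extension of the faces $\Phi_J$, one for each $J$. It does the same for each $K_\emptyset^{L,\xi}$, compatibly. So it suffices to bound the cone of
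$$\bigoplus_{L,\xi}R\Gamma(Y,\Phi_J^{L,\xi})\to R\Gamma(Y,\Phi_J).$$

If $|J|\le k/2$, the cone lies in degrees $\ge k/16-1$ by Proposition 4.4.1. If $|J|>k/2$, it lies in degrees $\ge k/(8|W|^r)$, by Proposition 4.2.2 applied to every $J'\supset J$.

Finally, $R\Gamma(Y,K_\emptyset)=R\Gamma(X_d,F)\otimes R\Gamma(Q)$, and likewise for $F^{L,\xi}$. The theorem follows. ∎

## 5. Deducing the Selmer moments

We now work over $\mathbb F_q$. We describe the local conditions in §5.1 and count in a congruence class in §5.2. We set up the sieve in §5.3 and prove Theorem 1.1.2 in §5.4. Constants implied by $\ll$ and $\asymp$ are independent of $d$.

### 5.1. Local conditions

View $s\in\Omega_d$ as a section of $\mathcal O(d)^{m+1}$. Put $a_v=\operatorname{ord}_v\Delta(s)$, and let $\mathfrak B(s)$ be the set of places with $a_v>0$. Write $|v|=q^{\deg v}$. For Haar measure on $\mathcal O_v^{m+1}$, the event $a_v\ge1$ has probability at most $\delta/|v|$. The event $a_v\ge2$ has probability $O(|v|^{-2})$.

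Let $G_v$ be the local Galois group, and let $\mathcal L_v\subset H^1(G_v,M)$ be the Kummer condition. Since $\ell\ne p$, it is the kernel of the map to $H^1(G_v,A_s[\ell^\infty]^{\kappa_0})$. For $T\subset M$, let $\mathcal L_v(T)$ be the preimage of $\mathcal L_v$ in $H^1(G_v,T)$, and put
$$\mathcal T_v(s,T)=|\mathcal L_v(T)|/|H^0(G_v,T)| .$$
For $T\subset\mathcal A[\ell]$, this agrees with Notation 1.1.1 [Sch, Lemma 3.8]. It lies in $[C^{-1},C]$, and it equals $1$ when $a_v=0$.

The Greenberg–Wiles formula gives [KS, §2.1]
$$|\operatorname{Sel}_\ell A_s|\gg\mathcal T(s).\tag{5.1}$$

The long exact cohomology sequence shows that these local ratios are multiplicative in short exact sequences, when the quotient is given the image condition. Filter $T\subset M$ by its intersections with the modules $\mathcal A[\ell]^i$. The graded pieces $T_i\subset\mathcal A[\ell]$ then satisfy
$$\mathcal T_v(s,T)\le\prod_{i=1}^{\kappa_0}\mathcal T_v(s,T_i).\tag{5.2}$$

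**Lemma 5.1.1.** *Fix a congruence condition over $\mathbb F_q$ and a place $v$ in $\mathfrak n$. The fiber of $s^*\mathcal A[\ell^\infty]$ at a tangential base point over $v$ is geometrically constant as $s$ varies in $X_d$. For rational $s$, this identifies the resulting $G_v$-modules, and hence the groups $\mathcal L_v$.*

*Proof.* In an affine chart of $\mathbb P^m$, join the formal arc of $s$ linearly to a fixed arc extending $\sigma$. The order of $\Delta$ is constant in the resulting family over $X_d\times\mathbb A^1$.

By Abhyankar's lemma, the fibers at the base point form a lisse sheaf with an action of tame inertia. Its monodromy has order prime to $p$, so it is constant along $\mathbb A^1$. Now compare the two endpoints. ∎

**Lemma 5.1.2.** *For $T\subset\mathcal A[\ell]$, there is a periodic function $b$ such that*
$$\int_{\mathcal O_v^{m+1}}\mathcal T_v(s,T)^\kappa\,ds=1+\frac{b(\deg v)}{|v|}+O(|v|^{-3/2}).$$
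*Let $\beta(T,\kappa)$ be the mean value of $b$. The product of these integrals over $\deg v\le d$ has order $d^{\beta(T,\kappa)}$.*

*Proof.* We may ignore the event $a_v\ge2$. A point with $a_v=1$ determines a point of the punctured normal bundle of the smooth locus of $\{\Delta=0\}$. By Abhyankar's lemma, the Tate modules of $\mathcal A$ and $\mathcal A/T$ define lisse sheaves with inertia action on this bundle.

The $\ell$-part of a component group is the torsion in the first inertia cohomology of the Tate module. So $\mathcal T_v(s,T)$ is a function of the Frobenius class in a fixed finite cover of the bundle. The Lang–Weil form of the Chebotarev theorem gives the expansion. The prime polynomial theorem gives the product. ∎

### 5.2. Counting in a congruence class

Suppose $s$ has no base points, and let $S\subset\mathfrak B(s)$. Let $N_S(s)$ be the number of classes in the arithmetic group $H^1(C_s,M)$ that lie in $\mathcal L_v$ for all $v\in S$. Thus $|\operatorname{Sel}_\ell A_s|^{\kappa_0}\le N_S(s)$. Define $\mathcal T_S(s)$ like $\mathcal T(s)$, using only the places in $S$.

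**Proposition 5.2.1.** *There are numbers $N'_S(s)$, depending only on $s$ and $S$, with the following properties. Suppose $d$ is large, $\deg\mathfrak n\le cd$, and $S$ is contained in $\mathfrak n$. Then*
$$\Big|\sum_{s\in X_d(\mathbb F_q)}\big(N_S(s)-N'_S(s)\big)\Big|\le C^dq^{\dim X_d-cd},\tag{5.3}$$
*and for every $s\in X_d(\mathbb F_q)$,*
$$|N'_S(s)|\le C^{1+|\mathfrak B(s)\setminus S|}\,\mathcal T_S(s)^{\kappa_0}.\tag{5.4}$$

*Proof.* Put frames at all geometric points over $S$, with base points compatible with Frobenius. Distinguish one point over each $v\in S$. A cocycle on $G_v$ is determined by its value $z_v$ on a generator of tame inertia and its value $\mu_v$ on a lift of Frobenius.

For $\mu=(\mu_v)$, let $\theta_\mu$ change the distinguished frames by $\mu$. With suitable signs, the fixed points of $\theta_\mu\circ\mathrm{Frob}$ on $H(s)$ are the framed arithmetic torsors whose cocycles take the values $\mu_v$. Here we use $M^\Gamma=0$.

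For each $\mu$, impose the condition that $(z_v,\mu_v)$ represents an element of $\mathcal L_v$ for all $v\in S$. Sum over $\mu$ and divide by $|M|^{|S|}$. This gives an operator $\Theta$ with nonnegative matrix entries such that
$$N_S(s)=\operatorname{tr}(\Theta\,\mathrm{Frob}\mid F_s).$$
By Lemma 5.1.1, $\Theta$ is an endomorphism of the geometric sheaf $F$. It commutes with $\rho$. Define
$$N'_S(s)=\operatorname{tr}\Big(\Theta\,\mathrm{Frob}\ \Big|\ \bigoplus_{L,\xi}F_s^{L,\xi}\Big).$$

To prove (5.3), expand the conditions on the $z_v$ in characters. This writes $\Theta$ as a linear combination, of total mass at most $C^d$, of elements of a finite group normalized by Frobenius. Each element twists $F$ and $\bigoplus F^{L,\xi}$ into Weil sheaves of weight zero.

Apply the trace formula to both. By Theorem 4.1.1, the terms from $H^i$ cancel for $i\le cd-3$. By Deligne's bound [Del2], each remaining eigenvalue contributes at most $q^{\dim X_d-i/2}$. By Proposition A.1, there are at most $C^d$ eigenvalues. This gives (5.3), after decreasing $c$.

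For (5.4), only Frobenius-stable $L$ contribute. Let $T$ be the image of $L$ in $M$. Then $L\cap M^*$ is the annihilator of $T$, and $H_1(C_s,L)\to H_1(C_s,T)$ is surjective by (2.1).

Consider the projector onto $F^{L,\xi}$. Averaging over $H_1(C_s,L\cap M^*)$ restricts it to framed torsors whose reduction modulo $T$ is one fixed torsor $\bar P$. On these, its matrix entries are bounded in absolute value by those of averaging over translations by $H_1(C_s,T)$.

So the contribution of $(L,\xi)$ is at most a weighted count of fixed orbits of $H_1(C_s,T)$ on this set. If the count is nonzero, then $\bar P$ descends uniquely to $\mathbb F_q$.

By the exact sequence relating $H^1_c$ and $H^1$, an orbit is determined by local data at the punctures. A place outside $S$ allows at most $|M|$ fixed choices. At $v\in S$, we choose one of the $|M/T|$ frames of $\bar P$, and then a cocycle with class in $\mathcal L_v$ lifting the cocycle of $\bar P$. There are at most $|\mathcal L_v(T)|\,|T|/|H^0(G_v,T)|$ such lifts.

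After dividing by $|M|$, the factor at $v$ is at most $\mathcal T_v(s,T)$. Now (5.4) follows from (5.2). ∎

### 5.3. The sieve

A *weight* is a function $g=\prod_vg_v$ such that:

- all the $g_v$ take values in a fixed interval $[B^{-1},B]$;
- $g_v=1$ when $a_v=0$;
- $g_v$ depends only on $s$ modulo $v^2$ when $a_v=1$.

Put $g_S=\prod_{v\in S}g_v$. Let $\mathbb E^*$ denote expectation in the model where the places of degree at most $d$ are independent and Haar distributed, and all other places are ignored.

Fix a small $\varepsilon>0$ and put $z_i=2^{-i}\varepsilon d$. Call a pair $(i,S)$ *admissible* if the places in $S$ have degree at most $z_i$, if $\deg S\le2z_0$, and if $\deg S>z_0$ whenever $i>0$. Define
$$w_{i,S}(s)=\mathbf 1_{S\subset\mathfrak B(s)}\prod_{j>i}\ \sum_{b=0}^{2j}(-1)^b\binom{n_j}{b},$$
where $n_j$ counts the places of $\mathfrak B(s)\setminus S$ with degree in $(z_{j+1},z_j]$.

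The inner sum equals $1$ if $n_j=0$, vanishes if $1\le n_j\le2j$, and always lies in $[0,2^{n_j}]$. Expanding the product writes $w_{i,S}$ as a signed sum of indicators $\mathbf 1_{S\cup S'\subset\mathfrak B(s)}$ with $\deg S'\le4z_0$.

For every $s\in\Omega_d$, there is an admissible pair with
$$w_{i,S}(s)=1\qquad\text{and}\qquad|\mathfrak B(s)\setminus S|\le\delta d/z_{i+1}=2^{i+1}\delta/\varepsilon.\tag{5.5}$$
To find it, take the least $i\ge0$ for which the places of $\mathfrak B(s)$ of degree at most $z_{i+1}$ have total degree at most $z_0$. Put these places in $S$. If $i>0$, add places of $\mathfrak B(s)$ of degree at most $z_i$ until the total exceeds $z_0$.

**Lemma 5.3.1.** *Let $g$ be a weight and let $B_0\ge1$. Put*
$$h(s)=\sum_{(i,S)}B_0^{\,2^i+|\mathfrak B(s)\setminus S|}\,w_{i,S}(s).$$
*Then $\mathbb E_d[g]$, $\mathbb E_d[gh]$ and $\mathbb E_d[gh^2]$ are all $\ll\mathbb E^*[g]$. If $q$ is large in terms of $B$ and $\delta$, then also $\mathbb E_d[g]\gg\mathbb E^*[g]$.*

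*Proof.* Put $A=1+\log B_0$. For an admissible pair, $e^{A2^i}\le e^{A}e^{A\deg S/z_i}$. Insert this inequality and sum over $S$, one dyadic range of degrees at a time. In a range $j>i$, a set $S$ that omits a place of $\mathfrak B(s)$ contributes only if it omits more than $2j$ of them.

We obtain $h\ll\sum_ie^{-2^i}h_i$, where, for a constant $B_1$,
$$h_i=\prod_{\substack{v\in\mathfrak B(s)\\ \deg v>z_{i+1}}}B_1\ \prod_{\substack{v\in\mathfrak B(s)\\ \deg v\le z_{i+1}}}e^{A\deg v/z_i}\ \prod_{j>i}\big(1+4^{-j}B_1^{N_j}\big).$$
Here $N_j$ counts the places of $\mathfrak B(s)$ with degree in $(z_{j+1},z_j]$.

Both $h_i$ and $h_i^2$ are positive combinations of weights with uniform bounds. The sum of $1/|v|$ over a dyadic range is $O(1)$, and $\sum_{\deg v\le z}\deg v/|v|\ll z$. So by independence,
$$\mathbb E^*[gh_i]+\mathbb E^*[gh_i^2]\le e^{O(i+1)}\,\mathbb E^*[g].\tag{5.6}$$

For the upper bound on $\mathbb E_d[g]$, we may set $g_v=B$ when $a_v\ge2$. This changes $\mathbb E^*[g]$ by a bounded factor. By (5.5), for a suitable $B_0$,
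$$g\le\sum_{(i,S)}B_0^{2^i}w_{i,S}\,g_S .$$
The right side is a combination of functions that are periodic modulo divisors of degree at most $12z_0\le d$. So its average over all sections equals its expectation under $\mathbb E^*$, which is $\ll\mathbb E^*[g]$ by (5.6).

This proves $\mathbb E_d[g]\ll\mathbb E^*[g]$, uniformly for weights with given bounds. Apply it to the weights making up $gh_i$ and $gh_i^2$. Together with (5.6), this gives the other two upper bounds.

For the lower bound, set $g_v=B^{-1}$ when $a_v\ge2$, and put $f=\sum_Sw_{0,S}\,g_S$. Tilt the independent model by $g$. For a small constant $\theta$, Markov's inequality shows that the bad places of degree at most $\theta z_0$ have total degree at most $z_0$ with probability at least $1/2$. Independently, with probability $\gg1$, no bad place has degree in $(\theta z_0,d]$. Hence $\mathbb E^*[f]\gg\mathbb E^*[g]$.

By periodicity, $\mathbb E_d[f]\gg\mathbb E^*[g]$ as well. The sections with $\Delta(s)=0$ can be ignored here, since they have density at most $\delta q^{-d}$, while $f\ll q^{8\varepsilon d}$.

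Finally, $f\le gh$ when $B_0\ge B$. So $\mathbb E_d[f]^2\le\mathbb E_d[g]\,\mathbb E_d[gh^2]$, which gives the lower bound. ∎

We also need to discard sections for which $\Delta(s)$ has a large square factor. Call $s$ *regular* if $\sum_{a_v\ge2}a_v\deg v\le\varepsilon d$.

**Lemma 5.3.2.** *The proportion of $s\in\Omega_d$ that are not regular is at most $C^dq^{-\varepsilon d/(3\delta)}$.*

*Proof.* For such $s$, we have $\Delta(s)=u^2u'$ over $\overline{\mathbb F}_q$ with $\deg u=n=\lceil\varepsilon d/3\rceil$.

The condition $\operatorname{ord}_x\Delta(s)\ge2b$ at a given point has codimension at least $\max(2,2b/\delta)$. For the second bound, make $\Delta$ monic in one variable; that coordinate must then agree with a root to order $2b/\delta$. Letting $x$ vary leaves codimension at least $b/\delta$. Conditions at the roots of $u$ are independent, since $2n\le d$. So our locus has codimension at least $n/\delta$.

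The locus is the projection of a variety defined by $O(d)$ equations of bounded degree. By Bézout's theorem, its closure has total degree at most $C^d$. The bound on its points follows. ∎

### 5.4. Proof of Theorem 1.1.2

Let $g=\prod_v\mathcal T_v(s,T)^\kappa$ for some $T\subset\mathcal A[\ell]$. The case $T=0$ gives $g=1$. We claim that
$$\mathbb E_d\left[\left(\frac{|\operatorname{Sel}_\ell A_s|}{\mathcal T(s)}\right)^{\kappa_0}g(s)\right]\ll\mathbb E^*[g].\tag{5.7}$$

It suffices to bound the contribution of sections without base points. Indeed, a common factor of degree $j$ reduces us to degree $d-j$, with relative weight $O(q^{-mj})$. Also, $\mathbb E^*[g]$ has the order of a power of $d$, by Lemma 5.1.2.

Choose $\varepsilon$ with $14\varepsilon<\min(c/2,1)$, where $c$ is as in Proposition 5.2.1. The quantity being averaged is at most $C^d$. So for large $q$, Lemma 5.3.2 lets us restrict to regular $s$. By (5.5), for a suitable $B_0$, the quantity is at most
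$$\sum_{(i,S)}B_0^{2^i}\,w_{i,S}(s)\,\frac{g_S(s)}{\mathcal T_S(s)^{\kappa_0}}\,N_S(s).\tag{5.8}$$

Expand $w_{i,S}$ into the indicators $\mathbf 1_{S\cup S'\subset\mathfrak B(s)}$. Partition the sections by their classes in $\mathbb P^m$ modulo $v^{a_v+1}$, for all $v\in S\cup S'$ and all $v$ with $a_v\ge2$.

Up to scalars, each part is $X_d(\mathbb F_q)$ for a congruence condition with $\deg\mathfrak n\le14\varepsilon d$. By Lemma 5.1.1, the coefficient of $N_S$ is constant on each part. It is at most $C^d$.

So (5.3) allows us to replace $N_S$ by $N'_S$ in the average of (5.8). There are $O(q^{14\varepsilon d})$ divisors $\mathfrak n$. Each carries at most $C^dq^{m\deg\mathfrak n}$ choices of the remaining data, and
$$\dim X_d=(m+1)(d+1)-m\deg\mathfrak n-1 .$$
The error in the average is therefore $O(C^dq^{-cd/2})$. This is exponentially small once $p_0$ is large.

Now reassemble the nonnegative functions $w_{i,S}$ and apply (5.4). After enlarging $B_0$, what remains is $\ll\mathbb E_d[gh]$. Lemma 5.3.1 gives (5.7).

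By (5.1), the exponent $\kappa_0$ in (5.7) may be lowered to $\kappa$. Taking $T=0$ proves the first assertion of the theorem. Summing over $T$ gives
$$\mathbb E_d\big[|\operatorname{Sel}_\ell A_s|^\kappa\big]\ll\max_Td^{\beta(T,\kappa)} .$$
Conversely, (5.1) and the lower bound in Lemma 5.3.1 give
$$\mathbb E_d\big[|\operatorname{Sel}_\ell A_s|^\kappa\big]\gg\mathbb E_d\big[\mathcal T(s)^\kappa\big]\gg\max_Td^{\beta(T,\kappa)} . \qquad ∎$$

## Appendix A. An exponential bound for Betti numbers

This appendix proves the bound used in Proposition 5.2.1. The same bound follows for each $F^{L,\xi}$, since these are summands of $F$.

**Proposition A.1.** *If $\deg\mathfrak n<d$, then $\sum_i\dim H^i(X_d,F)\le C^d$.*

*Proof.* We may replace $X_d$ by its affine cone. Then we must bound the Betti numbers of the smooth affine variety $V$ of pairs $(s,h)$ with $h\in H(s)$.

Let $V_j$ be the preimage in $V$ of a general affine subspace of dimension $j$. By the affine weak Lefschetz theorem (see [Kat]), restriction from $V_j$ to $V_{j-1}$ is bijective on $H^i$ for $i<j-1$ and injective for $i=j-1$. Hence
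$$\dim H^j(V)\le|\chi(V_j)|+|\chi(V_{j-1})| .$$
Forgetting the frames is a Galois cover whose group is an $\ell$-group of order at most $C^d$. Such a cover multiplies $\chi$ by its degree, so we may omit the frames.

It now suffices to show that the zeta function of $V_j$, over a large finite field of definition, has at most $C^d$ zeros and poles. We use Bombieri's bound [Bom]: for a variety in $\mathbb A^N$ defined by $n$ equations of degree at most $e$, this number is at most $(4e+9)^{N+n}$.

Put $G=M\rtimes\Gamma$. Let $u$ be the squarefree form with the same zeros as $\Delta(s)$, obtained by dividing $\Delta(s)$ by a fixed form. A point of $V_j$ is a section $s$, a normal $G$-cover of $\mathbb P^1$ that is étale away from $u=0$, and an equivariant lift of $s$ to the normalization of $\mathbb P^m$ in $\widetilde U$. These objects have no automorphisms, by (2.1).

The algebra $\mathcal R$ of the cover is a bundle $\bigoplus\mathcal O(-e_i)$ of rank $|G|$ with $0\le e_i\le Cd$. Fix one of the polynomially many splitting types. The multiplication, the $G$-action and the lift of $s$ are then given by $O(d)$ coefficients, subject to $O(d)$ equations of bounded degree. The remaining conditions can be written in the same form.

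- The algebra is normal, and étale away from $u=0$, exactly when $u$ times the inverse of the trace form is regular. To see this, work at a uniformizer $\varpi$ and recall that $p>|G|$. If $\varpi\mathcal R^\vee\subset\mathcal R$, then $\varpi\mathcal R^\vee$ is the Jacobson radical. Its endomorphism ring is $\mathcal R$, so $\mathcal R$ is normal. The converse follows from tameness. We add the entries of this regular matrix as variables.
- The action is generically simply transitive exactly when each nontrivial element of $G$ has trace zero.
- The form $u$ is squarefree exactly when $u$ and its partial derivatives generate an ideal containing the $(2\deg u)$th powers of both coordinates. The certificates for this form an affine space of constant dimension.

We obtain a variety with $O(d)$ variables and $O(d)$ equations of bounded degree. Over a field with $q'$ elements, its point count is the point count of the corresponding stratum of $V_j$, multiplied by a power of $q'$ and by the order of the automorphism group of the bundle. The latter is a power of $q'$ times at most $|G|$ factors $(q')^b-1$.

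All Frobenius weights involved lie in an interval of length $O(d)$. So dividing by one such factor multiplies the number of zeros and poles by at most $O(d)$. Summing over the splitting types completes the proof. ∎
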